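\documentclass[a4paper,leqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsmath,amssymb,amsthm,mathtools}
\usepackage{lmodern}
\usepackage{microtype}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem*{theo*}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\Qpb}{\overline{\mathbf{Q}}_p}
\newcommand{\Ainf}{\mathbf{A}_{\mathrm{inf}}}
\newcommand{\BdR}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\Dcris}{\mathbf{D}_{\mathrm{cris}}}
\newcommand{\NN}{\mathbf{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
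\newcommand{\OO}{\mathcal{O}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fin}{\mathfrak{i}}
\newcommand{\vp}{\varphi}
\newcommand{\Iw}{\mathrm{Iw}}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\fil}{Fil}
\DeclareMathOperator{\coh}{H}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Frobenius eigenvalues and Mordell--Weil ranks]{On Frobenius eigenvalues and the Mordell--Weil ranks of abelian varieties in cyclotomic extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a simple abelian variety over $\Q$ with good reduction at an odd prime $p$. Suppose that the Newton slope $1/2$ of the reduction has multiplicity congruent to $2$ modulo $4$, and that the Frobenius eigenvalues of this slope satisfy a multiplicative independence condition. We prove that $A(\Q(\mu_{mp^\infty}))$ is finitely generated for every $m$, as conjectured by Mazur. This applies whenever $\dim A\ge2$ and the reduction is simple and almost ordinary. The conditions at $p$ involve only the zeta function of the reduction. Nothing is assumed on Selmer groups, on modularity or on the image of Galois. We prove the same result over number fields unramified at $p$, using a prime of degree one.
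\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Let $A$ be an abelian variety over a number field $F$ and let $p$ be an odd prime. A conjecture going back to Mazur \cite{Mazur} predicts that the group $A(F(\mu_{p^\infty}))$ is finitely generated. For quotients of modular Jacobians over abelian fields, it follows from the theorems of Kato \cite{Kato} and Rohrlich \cite{Rohrlich}; see \cite{PT} for a recent version that is uniform in $p$. It is open in general, even for $F=\Q$. Dolce and Tropeano \cite{DT} have lately proved its analogue over function fields of characteristic zero, and they restate the problem over $\Q$ as their Conjecture~6.7.

When no Euler system is available, the usual approach starts from a hypothesis on a Selmer group. In the ordinary case, Mazur deduced finite generation from the cotorsionness of the Selmer group over the tower. In the non-ordinary case, that hypothesis is replaced by the non-vanishing of an algebraic $p$-adic $L$-function, as in the work of Perrin-Riou \cite{PR90} and Kim \cite{Kim}, or by the cotorsionness of the signed Selmer groups of Kobayashi \cite{Kobayashi} and B\"uy\"ukboduk--Lei \cite{BL}. Thus Lei and Ponsinet \cite{LP} bound the ranks of a supersingular abelian variety under two assumptions: the signed Selmer groups are cotorsion, and a certain sum of Coleman determinants of global classes is non-zero at all characters of large conductor. Related conditional results are in \cite{LL,DR}. These hypotheses are global and have to be verified for each variety separately.

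We show that for a large class of non-ordinary varieties, Mazur's conjecture follows from counting points on the reduction modulo $p$. Assume that $p$ is unramified in $F$ and that $A$ has good reduction at every $w\mid p$. Let $P_w\in\Z[X]$ be the characteristic polynomial of Frobenius at $w$. We call a root $\beta\in\Qpb$ of $P_w$ \emph{non-ordinary} if $0<\ord_p\beta<[F_w:\Qp]$. Consider the following conditions on a prime $v\mid p$ with $F_v=\Qp$.
\begin{enumerate}
\item[(H1)] The polynomial $P_v$ has exactly $2k$ roots of valuation $1/2$, counted with multiplicity, and $k$ is odd.
\item[(H2)] These roots can be listed as $\alpha_1,p/\alpha_1,\dots,\alpha_k,p/\alpha_k$, where $\alpha_1,\dots,\alpha_k$ are multiplicatively independent modulo the group generated by $p$ and by the remaining non-ordinary roots of all the $P_w$, $w\mid p$.
\end{enumerate}

\begin{theo*}[Theorem~\ref{thm:main}]
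Suppose that $A$ is simple over $F$ and that \textup{(H1)} and \textup{(H2)} hold for some $v$. Then $A(F(\mu_{mp^\infty}))$ is finitely generated for every $m\ge1$.
\end{theo*}

Take $F=\Q$ and $g=\dim A\ge2$. Both conditions hold if the reduction is simple of $p$-rank $g-1$, and (H2) holds if the Galois group of $P_p$ is as large as possible (Corollaries~\ref{cor:almost} and~\ref{cor:weyl}). The theorem applies to \emph{every} lift of such a reduction, whatever its rank and its endomorphisms, and however its local Galois representation decomposes. It also gives the analogue of Mordell's conjecture over the tower (Corollary~\ref{cor:curves}). For instance, if $f\in\Z[x]$ is any quintic congruent to $x^5+x^4-1$ modulo $3$, then the curve $y^2=f(x)$ has only finitely many points over $\Q(\mu_{3^\infty})$.

The proof has three steps. The first is valid for every abelian variety $B/\Q$ with good reduction at $p$. The Lie algebra of inertia moves the Hodge--Tate filtration, and this defines a space $\QQ(B)$ of symmetric bilinear forms on $\Lie B$. We prove that for each character $\theta$ of large conductor, the $\theta$-components and the $\theta^{-1}$-components of the logarithms of global points are orthogonal for all forms in $\QQ(B)$ (Theorem~\ref{thm:quadrics}). Only the local image of global cohomology is used, so neither cotorsionness nor the weak Leopoldt conjecture is needed. In the second step we suppose that $\QQ(B)$ contains a form of rank one. The relation then becomes linear, and a transcendence theorem of Waldschmidt shows that the rank is bounded (Theorem~\ref{thm:rankone}). In the third step we produce such a form from (H1) and (H2), by a parity argument on the constituents of the Tate module.

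Several ingredients have antecedents. The map of \S\ref{subsec:map} is modelled on Colmez's direct image of a $(\vp,\Gamma)$-module under a local diffeomorphism \cite{Colmez} and on the factorisations of the big logarithm in \cite{LLZ,BL}. Lemma~\ref{lem:disjoint} is a coordinate-free form of the comparison of valuations used for elliptic curves by Perrin-Riou \cite{PR03} and Sprung \cite{Sprung}, and for abelian varieties in \cite[\S3.2]{LP}. A related non-vanishing problem for $p$-adic logarithms of points is studied in \cite{BSW}.

We do not prove Mazur's conjecture in general, and we obtain no bound on Tate--Shafarevich groups. The space $\QQ(B)$ is zero for ordinary reduction and for elliptic curves with $a_p=0$, so the method gives nothing there. Theorems~\ref{thm:quadrics} and~\ref{thm:rankone} allow supersingular reduction, but (H2) excludes it. The role of (H1) is explained in Remark~\ref{rem:parity}.

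\section{Abelian varieties and Wach modules}

In this section we attach quadratic forms to an abelian variety, and we describe the local cohomology of its cyclotomic twists in terms of the Hodge--Tate decomposition.

\subsection{Cyclotomic characters and logarithms}
The prime $p$ is odd throughout. We fix embeddings $\Qb\subset\Qpb\subset\Cp$ and a compatible system $(\zeta_{p^n})$ of primitive $p^n$-th roots of unity. We write $\OO$ for the ring of integers of $\Cp$, normalise $\ord_p p=1$, and let $I\subset G_{\Qp}$ be the inertia group.

Put $K_n=\Q(\mu_{p^n})$ and identify $\gal(K_\infty/\Q)$ with $\Zp^\times=\Delta\times(1+p\Zp)$. Let $\Lambda=\Zp[[\Zp^\times]]$, and set $\lambda(a)=\log a/\log(1+p)\in\Zp$ for $a\in\Zp^\times$. If $\eta$ is a character of $\Delta$ and $n\ge1$, then
\[
\theta_{\eta,n}(a)=\eta(a)\,\zeta_{p^n}^{\lambda(a)}
\]
has conductor $p^{n+1}$. Every character of that conductor is conjugate to some $\theta_{\eta,n}$ under $G_{\Qp}$.

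In \S\S1--2, $B$ is an abelian variety of dimension $g$ over $\Q$, with good reduction at $p$ and with a fixed polarisation. We write $\Lie B$ for its Lie algebra over $\Qp$ and $\log\colon B(\Qpb)\to\Qpb\otimes\Lie B$ for the logarithm. For $P\in B(\Q(\mu_M))$ and a character $\theta$ of $\gal(\Q(\mu_M)/\Q)$, put
\[
\log_\theta P=\sum_{\sigma\in\gal(\Q(\mu_M)/\Q)}\theta(\sigma)^{-1}\log(\sigma P).
\]
If $h\in G_{\Qp}$ and $\theta^h=h\circ\theta$, then
\begin{equation}\label{eq:conj}
h(\log_\theta P)=\theta^h(h)\log_{\theta^h}P.
\end{equation}

\subsection{The quadratic forms attached to inertia}
Let $T$ be the $p$-adic Tate module of $B$, let $V=\Qp\otimes T$, and let $\rho$ be the action of $G_{\Qp}$ on $V$. Put $D=\Dcris(V)$, so that $\fil^{-1}D=D$, $\fil^1D=0$ and $D/\fil^0D=\Lie B$. The polarisation gives alternating pairings $\langle\,,\rangle\colon V\times V\to\Qp(1)=\Qp t$ and $[\,,]\colon D\times D\to\Qp$. The graded piece of degree zero of $\BdR\otimes V=\BdR\otimes D$ is the Hodge--Tate decomposition
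\[
\Cp\otimes V=(\Cp\otimes\fil^0D)\oplus\TT,\qquad \TT=\Cp t\otimes\Lie B.
\]
We write its elements as $a+tb$. Both summands are Lagrangian, and
\begin{equation}\label{eq:pairing}
\langle a+tb,tb'\rangle=t\,[a,b'].
\end{equation}
Since $\TT$ is stable under the diagonal action of Galois, we have
\begin{equation}\label{eq:move}
(h\otimes1)\TT=\rho(h)^{-1}\TT\qquad(h\in G_{\Qp}).
\end{equation}

Let $\fin\subset\mathfrak{gsp}(V)$ be the Lie algebra of the $p$-adic Lie group $\rho(I)$. For $\xi\in\Cp\otimes\fin$, define
\[
q_\xi(b,b')=t^{-1}\langle\xi(tb),tb'\rangle\in\Cp\qquad(b,b'\in\Cp\otimes\Lie B).
\]
This form is symmetric because $\TT$ is isotropic. We let $\QQ(B)$ be the $\Cp$-vector space of all the $q_\xi$.

\begin{lemm}\label{lem:Q}
The space $\QQ(B)$ is spanned by forms defined over $\Qp$. If $q\in\QQ(B)$ and $e\in\End(B_{\Qb})\otimes\Q$, then $q(eb,b')=q(b,e^\dagger b')$, where $\dagger$ is the Rosati involution.
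\end{lemm}
\begin{proof}
The group $\rho(G_{\Qp})$ normalises $\fin$. Applying $h\in G_{\Qp}$ to the coefficients of $q_\xi$ therefore gives a multiple of $q_{\xi'}$, where $\xi'$ is the conjugate of $\xi$ by $h\otimes\rho(h)$. So $\QQ(B)$ is Galois stable. Its basis in reduced echelon form is then Galois invariant, and $\Cp^{G_{\Qp}}=\Qp$.

An endomorphism $e$ commutes with an open subgroup of $I$, hence with $\fin$. It acts on $\TT$ through its action on the Lie algebra, and its adjoint for $\langle\,,\rangle$ is $e^\dagger$. This gives the second assertion.
\end{proof}

\subsection{Wach modules and the big logarithm map}
Let $\Ainf=W(\OO^\flat)$, let $\vartheta\colon\Ainf\to\OO$ be Fontaine's map and put $\vartheta_n=\vartheta\circ\vp^{-n}$. Let $\pi=[(\zeta_{p^n})_n]-1$, so that $t=\log(1+\pi)$ and $\vartheta_n(\pi)=\zeta_{p^n}-1$. We denote by $\HH\subset\Qp[[\pi]]$ the ring of series converging on the open unit disc.

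The Wach module $\NN(T)$ is free of rank $2g$ over $\Zp[[\pi]]$, and $\NN(V)=\NN(T)[1/p]$. We need the following facts. The first two are obtained from \cite[\S\S II.1, II.2 and III.4]{Berger04} by twisting $V(-1)$. The third is \cite[Theorem~A.3]{Berger03}, which applies because $V$ has no trivial quotient.
\begin{enumerate}
\item[(W1)] We have $\NN(T)\subset\pi^{-1}\Ainf\otimes T$ and $\NN(T)\subset\vp^*\NN(T)\subset\frac{\pi}{\vp(\pi)}\NN(T)$. In particular, $\NN(T)$ is stable under $\psi$.
\item[(W2)] The crystalline comparison isomorphism gives a $\vp$-equivariant inclusion $\HH\otimes_{\Zp[[\pi]]}\NN(T)\subset\HH\otimes D$. Its elementary divisors are $1$ and $t/\pi$, each $g$ times.
\item[(W3)] The Iwasawa cohomology $\coh^1_{\Iw}(\Qp,T)=\varprojlim\coh^1(\Qp(\mu_{p^n}),T)$ is isomorphic to $\NN(T)^{\psi=1}$ as a $\Lambda$-module.
\end{enumerate}

An element $y\in\NN(V)$ can thus be viewed in two ways. By (W1) it has an image $\vartheta_n(y)\in\Cp\otimes V$ for every $n\ge1$. By (W2) it is a $D$-valued function $y(\pi)$ on the open unit disc. In $\BdR^+$ we have $\vp^{-n}(\pi)=\zeta_{p^n}e^{t/p^n}-1$, which is a unit. Hence $\vp^{-n}(y)$ lies in $\BdR^+\otimes V=\fil^0(\BdR\otimes D)$. Expanding it to first order in $t$, we find that $\vartheta_n(y)=a+tb$ with
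\begin{equation}\label{eq:jet}
\begin{aligned}
a&=\vp^{-n}\bigl(y(\zeta_{p^n}-1)\bigr)\in\Cp\otimes\fil^0D,\\
b&\equiv p^{-n}\zeta_{p^n}\,\vp^{-n}\bigl(y'(\zeta_{p^n}-1)\bigr)\pmod{\fil^0D}.
\end{aligned}
\end{equation}
Here and below, $\vp$ acts $\Cp$-linearly on $\Cp\otimes D$.

For $x=\sum x_j\pi^j\in\HH\otimes D$, let $\mu_x$ be the $D$-valued distribution on $\Zp$ such that $\int\binom aj\,d\mu_x(a)=x_j$. Let $z=(z_n)\in\coh^1_{\Iw}(\Qp,T)$ correspond to $x\in\NN(T)^{\psi=1}$. Perrin-Riou's big logarithm $\LL(z)$ is the distribution attached to $(1-\vp)x$, which is the restriction of $\mu_x$ to $\Zp^\times$ (see \cite{PR94,LLZ}). For a character $\eta$ of $\Delta$, we put
\[
y_\eta(z)=\vp^{-1}\int_{\Zp^\times}\eta(a)(1+\pi)^{\lambda(a)}\,d\mu_x(a)\ \in\ \HH\otimes D,
\]
with $\vp^{-1}$ acting on $D$ only. In other words, we substitute the variable $\pi$ of the Wach module for the Iwasawa variable. The map $y_\eta$ is semilinear for the homomorphism $\Lambda\to\Zp[[\pi]]$ sending $a$ to $\eta(a)(1+\pi)^{\lambda(a)}$.

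Let $n\ge1$ and $\theta=\theta_{\eta,n}$. For $u\in\Qp(\mu_{p^{n+1}})\otimes D$, write $R_\theta(u)=\sum_\sigma\theta(\sigma)^{-1}\sigma(u)$, where $\sigma$ runs over $\gal(\Qp(\mu_{p^{n+1}})/\Qp)$. The interpolation formulae for $\LL$ provide non-zero constants $c_\theta$ and $c'_\theta$ with the following properties. First \cite[Theorem~B.5]{LZ},
\begin{equation}\label{eq:value}
\vp^{-n}\bigl(y_\eta(z)(\zeta_{p^n}-1)\bigr)=c_\theta R_\theta(\exp^*z_{n+1}).
\end{equation}
Secondly \cite[Theorem~3.1.2]{LVZ}, if $z_{n+1}$ is the Bloch--Kato exponential of $u$, then \eqref{eq:value} vanishes and
\begin{equation}\label{eq:derivative}
\vp^{-n}\bigl(y_\eta(z)'(\zeta_{p^n}-1)\bigr)\equiv c'_\theta R_\theta(u)\pmod{\fil^0D}.
\end{equation}

\subsection{From Iwasawa cohomology to the Wach module}\label{subsec:map}

\begin{prop}\label{prop:wach}
For every $z\in\coh^1_{\Iw}(\Qp,T)$, the element $y=y_\eta(z)$ belongs to $\NN(V)$.
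\end{prop}
\begin{proof}
Let $e_1,\dots,e_{2g}$ be a basis of $\NN(T)$ and write $y=\sum f_ie_i$. By (W2), $(t/\pi)f_i\in\HH$. We show that the $f_i$ are holomorphic, and then that they are bounded.

The zeros of $t/\pi$ are simple, and each is conjugate to $w=\zeta_{p^n}-1$ for some $n\ge1$. The vectors $e_i(w)$ span a space of dimension $g$ by (W2). By \eqref{eq:jet}, this space is $\Cp\otimes\vp^n\fil^0D$, and by \eqref{eq:value} it contains $y(w)$. Therefore $y=\sum c_ie_i+(\pi-w)y_1$, with constants $c_i$ and with $y_1$ holomorphic. The coordinates of $y_1$ have at most simple poles, so the $f_i$ are regular at $w$. Hence $f_i\in\HH$.

Fix an $\OO$-lattice $D_0\subset\Cp\otimes D$. Now let $n\ge1$, and let $w\in\Cp$ be any element with $\ord_pw=p^{-n}$. Then $w_n=(1+w)^{p^n}-1$ has valuation $1$. Write $N(w)=\sum_i\OO e_i(w)$, and similarly for $w_n$. The constants $c_1,c_2$ below do not depend on $n$ or $w$.

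On the circle of valuation $1$ we have $|t/\pi|=1$, so (W2) gives $p^{c_1}D_0\subset N(w_n)$. By (W1), $\vp^n(e_i)\in\frac{\pi}{\vp^n(\pi)}\NN(T)$. Evaluating at $w$ gives $\vp^nN(w_n)\subset(w/w_n)N(w)$. Consequently
\begin{equation}\label{eq:lattice}
\vp^nD_0\subset p^{-c_1-1}N(w).
\end{equation}

The module $\NN(T)\subset\HH\otimes D$ is bounded on the disc of radius $p^{-1/p}$, and $|j!|\le p^{1-j/p}$. So the vectors $j!\,x_j$ are bounded uniformly in $j$ and in $x\in\NN(T)$. Every monomial in $b$ is an integral combination of the polynomials $j!\binom bj$. It follows that
\begin{equation}\label{eq:moments}
\int_{\Zp}\Phi(b)\,d\mu_x(b)\in p^{-c_2}D_0\qquad\text{for all }x\in\NN(T),\ \Phi\in\OO\langle b\rangle.
\end{equation}

Let $x\in\NN(T)^{\psi=1}$ correspond to $z$. For $0<a<p^{n+1}$ prime to $p$, put $x^{(a)}=\psi^{n+1}((1+\pi)^{-a}x)\in\NN(T)$. The operator $\psi$ acts on $\HH\otimes D$ as $\psi\otimes\vp^{-1}$. Splitting $\Zp^\times$ into classes modulo $p^{n+1}$ therefore gives
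\[
y(w)=\vp^n\sum_a\eta(a)\int_{\Zp}(1+w)^{\lambda(a+p^{n+1}b)}\,d\mu_{x^{(a)}}(b).
\]
We have $\lambda(a+p^{n+1}b)=\lambda(a)+p^n\lambda_a(b)$ with $\lambda_a\in\Zp\langle b\rangle$. The integrand is thus
\[
(1+w)^{\lambda(a)}\exp\bigl(\lambda_a(b)\log(1+w_n)\bigr)\in\OO\langle b\rangle.
\]
By \eqref{eq:moments} and \eqref{eq:lattice}, $y(w)\in p^{-c_1-c_2-1}N(w)$. As $w$ is not a zero of $t/\pi$, the $e_i(w)$ are independent, and so $|f_i(w)|\le p^{c_1+c_2+1}$. The $f_i$ are therefore bounded on a sequence of circles whose radii tend to $1$. This means that $f_i\in\Zp[[\pi]][1/p]$.
\end{proof}

\subsection{Linear disjointness}
The next lemma says that for large $n$, the values of $\vartheta_n$ are independent of any fixed elements of $\Cp$. We shall apply it to the coordinates of $\TT$.

\begin{lemm}\label{lem:disjoint}
Let $x_1,\dots,x_r\in\Ainf[1/p]$ and $c_1,\dots,c_r\in\Cp$. For all sufficiently large $n$, if $\sum_i\vartheta_n(x_i)c_i=0$, then $\sum_i\vartheta_n(x_i)h(c_i)=0$ for every $h\in I$.
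\end{lemm}
\begin{proof}
Let $\breve K=W(\overline{\F}_p)[1/p]$. The $\breve K$-span of the $c_i$ has a basis $(d_l)$ whose valuations are distinct modulo $\Z$. Indeed, suppose that $d_1,\dots,d_{l-1}$ have been chosen and that $d$ is outside their span. If $\ord_pd\equiv\ord_pd_j$ modulo $\Z$, we can increase $\ord_pd$ by subtracting a multiple of $d_j$, because $\breve K$ and $\Cp$ have the same residue field. This process stops, since $d$ is at positive distance from the span.

Let $Y$ be the $\breve K$-span of the $x_i$. Then $Y\cap\Ainf$ is a lattice in $Y$, and its reduction modulo $p$ is a finite-dimensional $\overline{\F}_p$-subspace of $\OO^\flat$. Choose a basis $(y_j)$ of this lattice whose reductions have distinct valuations $s_j$. For large $n$ we have $\ord_p\vartheta_n(y_j)=s_j/p^n$, and the numbers $s_j/p^n+\ord_pd_l$ are distinct modulo $\Z$. The products $\vartheta_n(y_j)d_l$ are then linearly independent over $\breve K$.

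Write $x_i=\sum_ja_{ij}y_j$ and $c_i=\sum_lb_{il}d_l$. The group $I$ fixes $\breve K$, so for $h\in I$,
\[
\sum_i\vartheta_n(x_i)h(c_i)=\sum_{j,l}\Bigl(\sum_i\vp^{-n}(a_{ij})b_{il}\Bigr)\vartheta_n(y_j)h(d_l).
\]
If this vanishes for $h=1$, then all the inner sums vanish.
\end{proof}

\begin{prop}\label{prop:tangent}
Let $y_1,\dots,y_r\in\NN(V)$, and let $M_n\subset\Cp\otimes V$ be the $\Cp$-span of the $\vartheta_n(y_i)$. For all sufficiently large $n$,
\[
\xi(M_n\cap\TT)\subset M_n+\TT\qquad\text{for every }\xi\in\Cp\otimes\fin.
\]
\end{prop}
\begin{proof}
Multiplying the $y_i$ by $\pi$ does not change $M_n$, so we may suppose that $y_i\in\Ainf[1/p]\otimes V$. Let $u_1,\dots,u_g$ be a basis of $\TT$. In a $\Qp$-basis of $V$, form the matrix with columns $\vartheta_n(y_i)$ and $u_j$. By Laplace expansion, each of its minors has the shape considered in Lemma~\ref{lem:disjoint}, with data independent of $n$. So for large $n$, a vanishing minor still vanishes when the $u_j$ are replaced by $(h\otimes1)u_j$ with $h\in I$. By \eqref{eq:move},
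\begin{equation}\label{eq:maximal}
\dim(M_n+\gamma\TT)\le\dim(M_n+\TT)\qquad\text{for all }\gamma\in\rho(I).
\end{equation}

Fix such an $n$, and let $u\in M_n\cap\TT$. By linearity we may take $\xi\in\fin$. For large $s$, the element $\gamma_s=\exp(p^s\xi)$ lies in $\rho(I)$. The space $M_n+\gamma_s\TT$ contains $M_n$, the vectors $\gamma_su_j$ and the vector $p^{-s}(\gamma_su-u)$. As $s\to\infty$, these vectors tend to $u_j$ and $\xi u$. Rank is lower semicontinuous, so \eqref{eq:maximal} gives
$\dim(M_n+\TT+\Cp\xi u)\le\dim(M_n+\TT)$.
\end{proof}

\section{Logarithms of global points}

We now apply Proposition~\ref{prop:tangent} to the localisations of global classes.

\subsection{Global Iwasawa cohomology}
Let $\Sigma$ consist of $p$, $\infty$ and the primes of bad reduction of $B$, and let $\Q_\Sigma$ be the maximal extension of $\Q$ unramified outside $\Sigma$. The $\Lambda$-modules
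\[
\coh^i_{\Iw,\Sigma}(T)=\varprojlim_n\coh^i(\Q_\Sigma/K_n,T)
\]
are finitely generated (see \cite[\S12.2]{Kato}). We write $\kappa\colon B(K_n)\to\coh^1(\Q_\Sigma/K_n,T)$ for the Kummer map. Locally at $p$ and with coefficients in $V$, we have $\kappa=\exp\circ\log$ by \cite[Example~3.11]{BK}.

\begin{lemm}\label{lem:lift}
There is an element $\tau_0\ne1$ of $1+p\Zp$ with the following property. For all $n\ge1$ and $P\in B(K_n)$, the class $\kappa(\tau_0P-P)$ is the image of an element of $\coh^1_{\Iw,\Sigma}(T)$.
\end{lemm}
\begin{proof}
Shapiro's lemma gives exact sequences of $\Lambda$-modules
\[
\coh^1_{\Iw,\Sigma}(T)\to\coh^1(\Q_\Sigma/K_n,T)\to\coh^2_{\Iw,\Sigma}(T)^{\gal(K_\infty/K_n)}.
\]
The right-hand terms form an increasing chain of submodules of a noetherian module. The chain stabilises, so some $\tau_0\ne1$ acts trivially on all of them.
\end{proof}

Note that $\coh^2_{\Iw,\Sigma}(T)$ is not required to be torsion.

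\begin{lemm}\label{lem:reciprocity}
Let $z\in\coh^1(\Q_\Sigma/K_n,T)$, let $P'\in B(K_n)$ and let $\theta$ be a character of $\gal(K_n/\Q)$. Then $[R_\theta(\exp^*z),\log_{\theta^{-1}}P']=0$.
\end{lemm}
\begin{proof}
For $\sigma'\in\gal(K_n/\Q)$, the local invariants of $z\cup\kappa(\sigma'P')$ lie in $\Zp$ and have sum zero. They vanish away from $p$, where the Kummer class is torsion. There is only one prime of $K_n$ above $p$, so
\[
\sum_\sigma[\sigma\exp^*z,\log(\sigma\sigma'P')]=0.
\]
Multiply by $\theta(\sigma')=\theta(\sigma)^{-1}\theta(\sigma\sigma')$ and sum over $\sigma'$.
\end{proof}

\subsection{Quadratic relations}

\begin{theo}\label{thm:quadrics}
Let $B/\Q$ be an abelian variety with good reduction at $p$, and let $m$ be prime to $p$. For all sufficiently large $n$, and every character $\theta$ of $\gal(\Q(\mu_{mp^n})/\Q)$ whose conductor is divisible by $p^n$, we have
\[
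q(\log_\theta P,\log_{\theta^{-1}}P')=0
\]
for all $q\in\QQ(B)$ and all $P,P'\in B(\Q(\mu_{mp^n}))$.
\end{theo}
\begin{proof}
Suppose first that $m=1$. By \eqref{eq:conj} and Lemma~\ref{lem:Q}, we may replace $\theta$ by a conjugate. After shifting the index, we may thus take $\theta=\theta_{\eta,n}$ and $P,P'\in B(K_{n+1})$, with $\eta$ fixed.

Let $M_n$ be the span of the vectors $\vartheta_n(y_\eta(z))$, where $z$ runs over the localisations of the elements of $\coh^1_{\Iw,\Sigma}(T)$. These vectors are defined thanks to Proposition~\ref{prop:wach}. By semilinearity, it suffices to let $z$ run over a fixed finite set of generators. So Proposition~\ref{prop:tangent} applies to $M_n$.

By Lemma~\ref{lem:lift}, there is a global class $z$ with $z_{n+1}=\kappa(\tau_0P-P)$. Formulae \eqref{eq:jet}, \eqref{eq:value} and \eqref{eq:derivative} show that $\vartheta_n(y_\eta(z))$ is a non-zero constant times $(\theta(\tau_0)-1)\,t\log_\theta P$. For large $n$ we have $\theta(\tau_0)\ne1$, and hence
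\[
u=t\log_\theta P\in M_n\cap\TT.
\]
Put $u'=t\log_{\theta^{-1}}P'$. This vector is orthogonal to $\TT$. By \eqref{eq:pairing}, \eqref{eq:jet}, \eqref{eq:value} and Lemma~\ref{lem:reciprocity}, it is also orthogonal to $M_n$. Proposition~\ref{prop:tangent} now gives $\langle\xi u,u'\rangle=0$ for all $\xi\in\Cp\otimes\fin$, which is the assertion.

For general $m$, write $\gal(\Q(\mu_{mp^n})/\Q)=\Delta_m\times\gal(K_n/\Q)$, and let $\theta_p$ be the restriction of $\theta$ to the second factor. The variety $B_m=\Res_{\Q(\mu_m)/\Q}B$ has good reduction at $p$. Over $\Qb$ it is $B^{\Delta_m}$, and we give it the product polarisation. Inertia acts diagonally on its Tate module. So for $q\in\QQ(B)$, the orthogonal sum of copies of $q$ belongs to $\QQ(B_m)$. Apply the first case to the points $(\delta P)_{\delta}$ and $(\delta\delta'P')_{\delta}$ of $B_m(K_n)$, where $\delta'\in\Delta_m$. We obtain
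\[
\sum_{\delta\in\Delta_m}\ \sum_{\sigma,\sigma'\in\gal(K_n/\Q)}\theta_p(\sigma^{-1}\sigma')\,
q\bigl(\log(\sigma\delta P),\log(\sigma'\delta\delta'P')\bigr)=0.
\]
Multiplying by $\theta(\delta')$ and summing over $\delta'$ completes the proof.
\end{proof}

\section{Growth of ranks}

\subsection{Logarithms in a fixed hyperplane}
We use the following theorem of Waldschmidt. It is the $p$-adic case of \cite[Theorem~4.1]{Wald88} for an abelian variety, with no derivatives; see also \cite{Wald83}. The hyperplane need not be defined over $\Qb$.

\begin{theo}[Waldschmidt]\label{thm:wald}
Let $X$ be an abelian variety of dimension $d\ge1$ over $\Qb$. Let $Z\subset X(\Qb)$ be a finitely generated subgroup whose logarithms lie in a hyperplane of $\Lie X_{\Cp}$. Then $X$ has a non-zero quotient in which the image of $Z$ has rank at most $2d(d-1)$.
\end{theo}

\begin{lemm}\label{lem:kernel}
Let $X$ be a simple abelian variety over $\Qb$ such that $E=\End(X)\otimes\Q$ is a field. Let $\omega\ne0$ be a linear form on $\Lie X_{\Cp}$ on which $E$ acts through an embedding $E\subset\Qb$, and let $E_1\subset\Qb$ be a finite extension of $E$. Then the $E_1$-linear map
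\[
\ell\colon E_1\otimes_E(X(\Qb)\otimes\Q)\to\Cp,\qquad c\otimes P\mapsto c\,\omega(\log P),
\]
has finite-dimensional kernel.
\end{lemm}
\begin{proof}
Let $s=[E_1:E]$. A basis of $E_1/E$ identifies the source of $\ell$ with $X^s(\Qb)\otimes\Q$, and $\ell$ with a non-zero linear form in the logarithm. Let $Z\subset\ker\ell$ be an $E_1$-subspace of finite dimension $r$, and put $d=s\dim X$. Every non-zero quotient of $X^s$ maps onto $X$. So by Theorem~\ref{thm:wald}, there is a non-zero $E$-linear map $f\colon E_1\to E$ such that $Z_0=(f\otimes1)Z$ has dimension at most $2d(d-1)$ over $\Q$.

Every $E$-linear form on $E_1$ is of the shape $x\mapsto f(cx)$, and $Z$ is stable under $E_1$. Hence $Z\subset E_1\otimes_EZ_0$, and $r\le2d(d-1)$.
\end{proof}

\subsection{Bounding Mordell--Weil ranks using a form of rank one}
For the rest of the paper, $F$ is a number field in which $p$ is unramified, and $A/F$ is an abelian variety with good reduction above $p$. We take $B=\Res_{F/\Q}A$, which has good reduction at $p$.

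\begin{theo}\label{thm:rankone}
Suppose that $A$ is simple over $F$ and that $\QQ(B)$ contains a form of rank one. Then $A(F(\mu_{mp^\infty}))$ is finitely generated for every $m\ge1$.
\end{theo}
\begin{proof}
We may suppose that $p\nmid m$. The linear forms $\omega$ with $\omega\otimes\omega\in\QQ(B)$ make up an algebraic cone, which is defined over $\Qp$ by Lemma~\ref{lem:Q}. We can therefore choose such a form $\omega\ne0$ with coefficients in $\Qpb$.

\emph{Step 1: the factor of $B$ seen by $\omega$.} By Lemma~\ref{lem:Q}, we have $\omega(eb)\omega(b')=\omega(b)\omega(e^\dagger b')$ for all $e\in\End(B_{\Qb})\otimes\Q$. Hence $\omega\circ e=\iota(e)\omega$, where $\iota$ is a ring homomorphism to $\Qb$ satisfying $\iota(e^\dagger)=\iota(e)$. It factors through a simple factor $E$ of the endomorphism algebra. This factor is a field on which the Rosati involution is trivial, so it is totally real. It corresponds to a simple quotient $\varpi\colon B_{\Qb}\to X$ which has multiplicity one in $B_{\Qb}$ and satisfies $\End(X)\otimes\Q=E$. The form $\omega$ factors through $\varpi$. We identify $E$ with $\iota(E)$.

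\emph{Step 2: choice of auxiliary fields.} Let $E_0$ be generated over $E$ by the values of the Dirichlet characters modulo $mp$. Let $E'\subset\Qpb$ be a finite extension of $\Qp$ containing $E_0$ and the coefficients of $\omega$. Choose $s\ge1$ such that the cyclotomic character maps $G_{E'}$ onto a group containing $1+p^s\Zp$, and put $E_1=E_0(\mu_{p^s})$. Every element of $\gal(E_1(\mu_{p^\infty})/E_1)$ is then induced by an element of $G_{E'}$.

Let $\ell$ be the map of Lemma~\ref{lem:kernel}. Choose a number field $L$ over which $X$, its endomorphisms and $\varpi$ are defined. Since $\ker\ell$ has finite dimension, we can enlarge $L$ so that $G_L$, acting on points, fixes $\ker\ell$ pointwise.

\emph{Step 3: new points have torsion image in $X$.} Put $G_n=\gal(\Q(\mu_{mp^n})/\Q)$. Take $n\ge2$ so large that Theorem~\ref{thm:quadrics} applies and that some $\tau\in G_L$ generates $\ker(G_n\to G_{n-1})$. Let $Z_n\subset B(\Q(\mu_{mp^n}))$ be the kernel of the trace $1+\tau+\dots+\tau^{p-1}$. For $P\in Z_n$ and a character $\theta$ of $G_n$, put
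\[
x_\theta=\sum_{\sigma\in G_n}\theta(\sigma)^{-1}\otimes\varpi(\sigma P)\ \in\ \Qb\otimes_E(X(\Qb)\otimes\Q).
\]
We claim that $x_\theta=0$. This is clear if $\theta(\tau)=1$. Otherwise Theorem~\ref{thm:quadrics} gives
\[
\omega(\log_\theta P)\,\omega(\log_{\theta^{-1}}P)=0.
\]
Since $E$ is totally real, complex conjugation acts on the first factor of the tensor product, and it exchanges $x_\theta$ with $x_{\theta^{-1}}$. So we may suppose that $\omega(\log_\theta P)=0$. Let $\Theta$ be the set of conjugates of $\theta$ over $E_1$. By \eqref{eq:conj} and Step~2, $\omega(\log_{\theta'}P)=0$ for all $\theta'\in\Theta$. For each $\sigma\in G_n$, the element $\sum_{\theta'\in\Theta}\theta'(\sigma)x_{\theta'}$ has coefficients in $E_1$, and hence lies in $\ker\ell$. It is thus fixed by $\tau$. It is also killed by the trace, so it is zero. Linear independence of characters gives $x_\theta=0$, as claimed. Summing over $\theta$ shows that $\varpi(P)$ is torsion.

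\emph{Step 4: conclusion.} The group $Z_n$ is finitely generated and Galois stable. The identity component $B'$ of its Zariski closure is therefore an abelian subvariety of $B$ over $\Q$, and $\varpi(B')=0$ by Step~3. Suppose that $B'\ne0$. By adjunction there is a non-zero map $B'_F\to A$, which is surjective because $A$ is simple. So every conjugate of $A$ is a quotient of $B'_{\Qb}$, and $X$ is an isogeny factor of $B'_{\Qb}$. Since $X$ has multiplicity one in $B_{\Qb}$, this contradicts $\varpi(B')=0$.

Thus $Z_n$ is finite for all large $n$, and the rank of $B(\Q(\mu_{mp^n}))$ is constant from some $n=n_1$ on. By Imai's theorem \cite{Imai}, the torsion subgroup of $B(\Q(\mu_{mp^\infty}))$ is finite, say of order $N$. For $P\in B(\Q(\mu_{mp^\infty}))$ and $\sigma$ fixing $\Q(\mu_{mp^{n_1}})$, the point $\sigma P-P$ is torsion. Hence $NP\in B(\Q(\mu_{mp^{n_1}}))$, and $B(\Q(\mu_{mp^\infty}))$ is finitely generated. It has $A(F(\mu_{mp^\infty}))$ as a direct factor.
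\end{proof}

\subsection{Frobenius eigenvalues}
Let $V^0\subset V$ be the rational Tate module of the formal group of $B$. The quotient $V/V^0$ is unramified, so $\TT\subset\Cp\otimes V^0$. Taking orthogonal complements gives $\Cp\otimes(V^0)^\perp\subset\TT$. Hence
\[
W=V^0/(V^0)^\perp
\]
is a symplectic crystalline representation, and the image $\overline{\TT}$ of $\TT$ is Lagrangian in $\Cp\otimes W$. The form $q_\xi$ can be computed on $\overline{\TT}$ from the action of $\xi$ on $W$.

By the \emph{roots} of a crystalline representation $U$ of $G_{\Qp}$, possibly with coefficients, we mean the eigenvalues of $\vp^{-1}$ on $\Dcris(U)$. The roots of $V$ are those of the polynomial $\prod_{w\mid p}P_w(X^{[F_w:\Qp]})$. The roots of $W$ are the ones with valuation strictly between $0$ and $1$.

Assume (H1) and (H2) for a prime $v$. The factor $A_{F_v}$ of $B_{\Qp}$ gives a direct summand $W_v$ of $W$, with $W_v\simeq W_v^*(1)$. Its roots are the non-ordinary roots of $P_v$. By (H2), each $\alpha_i$ and each $p/\alpha_i$ is a simple root of $W$.

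\begin{lemm}\label{lem:parity}
For some $i$, the numbers $\alpha_i$ and $p/\alpha_i$ are roots of the same irreducible constituent of $\Qpb\otimes W_v$.
\end{lemm}
\begin{proof}
For a constituent $U$, let $r(U)$ be the number of its roots of valuation $1/2$. Let $\mathcal C$ be the set of constituents with $r(U)>0$. Each of them occurs once, and $\sum_{U\in\mathcal C}r(U)=2k$. The duality $U\mapsto U^*(1)$ acts on $\mathcal C$ and replaces each root $\beta$ by $p/\beta$. It is enough to show that it has a fixed point, so suppose that it has none.

Conjugation of the coefficients by $\gal(\Qpb/\Qp)$ also acts on $\mathcal C$. It commutes with duality and preserves the valuations of the roots. Let $\mathcal C'$ be an orbit and put $r(\mathcal C')=\sum_{U\in\mathcal C'}r(U)$. The product of the roots counted by $r(\mathcal C')$ lies in $\Qp$, so $r(\mathcal C')$ is even. Two distinct dual orbits therefore contribute a multiple of $4$ together.

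Suppose that $\mathcal C'$ is its own dual. It has even cardinality, because duality has no fixed point. For $U\in\mathcal C'$, the valuations of the roots of $U$ are symmetric about $1/2$. Hence $r(U)\equiv\dim U\pmod2$, and the root of $\det U$ has valuation $\frac12\dim U$. As $\det U$ is a crystalline character of $G_{\Qp}$, this valuation is its Hodge--Tate weight, which is an integer. So $r(U)$ is even, and $4$ divides $r(\mathcal C')=|\mathcal C'|\,r(U)$.

It follows that $4$ divides $2k$, contrary to (H1).
\end{proof}

\begin{prop}\label{prop:transvection}
Under \textup{(H1)} and \textup{(H2)}, the space $\QQ(B)$ contains a form of rank one.
\end{prop}
\begin{proof}
Let $G\subset\GL(\Qpb\otimes W)$ be the Zariski closure of the image of $G_{\Qp}$, and let $\fg\subset\mathfrak{gsp}$ be its Lie algebra. The Lie algebra of the image of $G_{\Qp}$ has the same derived algebra as its algebraic hull \cite[Corollary~7.9]{Borel}, and $G_{\Qp}/I$ is abelian. Hence $[\fg,\fg]$ is contained in the image of $\Qpb\otimes\fin$.

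The operator $\vp^{-1}$ is a tensor automorphism of the fibre functor $\Dcris$. After choosing an isomorphism of fibre functors over $\Qpb$, it defines an element $\phi\in G(\Qpb)$. The eigenvalues of $\phi$ on any representation of $G$ are the roots of that representation. A crystalline representation with finite image is unramified, and the order of its crystalline Frobenius is the order of the image. Applying this to a faithful representation of $G/G^\circ$, we see that $\phi$ generates $G/G^\circ$.

Let $i$ be as in Lemma~\ref{lem:parity}, and let $e_+,e_-\in\Qpb\otimes W$ be eigenvectors of $\phi$ for $\alpha_i$ and $p/\alpha_i$. By (H2), there is a homomorphism $\nu\colon\Qpb^\times\to\Q$ with $\nu(\alpha_i)=1$ which kills $p$ and every root of $W$ other than $\alpha_i$ and $p/\alpha_i$. The semisimple part of $\phi$ generates a diagonalisable subgroup of $G$, whose character group is the group generated by the roots of $W$. So $\nu$ defines an element $\xi_0\in\fg$. It satisfies $\xi_0e_\pm=\pm e_\pm$ and is zero on the other generalised eigenspaces of $\phi$. Having trace zero, $\xi_0$ is symplectic. Therefore $e_+$ and $e_-$ are orthogonal to $\ker\xi_0$, and $\langle e_+,e_-\rangle\ne0$.

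Let $\fg=\bigoplus_{j=-2}^2\fg_j$ be the eigenspace decomposition for $\operatorname{ad}\xi_0$. For $j\ne0$ we have $\fg_j\subset[\fg,\fg]\subset\mathfrak{sp}$. We claim that $\fg_2\ne0$.

The $\fg$-module generated by $e_-$ is stable under $\phi$, and hence under $G$. It has $p/\alpha_i$ as a root. Since this root of $W$ is simple, the constituent found in Lemma~\ref{lem:parity} occurs in this module, which therefore contains $e_+$. On the other hand, the line through $e_-$ is stable under $\fg_j$ for $j\le0$. By the Poincar\'e--Birkhoff--Witt theorem, the module is generated from $e_-$ by $\fg_1\oplus\fg_2$. So either $\fg_2\ne0$, or there are $\xi,\xi'\in\fg_1$ such that $\xi\xi'e_-$ is a non-zero multiple of $e_+$. In the second case, the quantity $\langle\xi\xi'e_-,e_-\rangle=-\langle\xi'e_-,\xi e_-\rangle$ is antisymmetric in $\xi$ and $\xi'$. Hence
\[
\langle[\xi,\xi']e_-,e_-\rangle=2\langle\xi\xi'e_-,e_-\rangle\ne0,
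\]
and again $\fg_2\ne0$. By symmetry, $\fg_{-2}\ne0$.

An element of $\fg_{\pm2}$ sends $e_\mp$ to a multiple of $e_\pm$, and it kills $e_\pm$ and $\ker\xi_0$. So both transvections $u\mapsto t^{-1}\langle e_\pm,u\rangle e_\pm$ lie in $[\fg,\fg]$, and they lift to $\Qpb\otimes\fin$. The corresponding forms on $\overline{\TT}$ are the squares of the linear forms $t^{-1}\langle e_\pm,\cdot\rangle$. If both vanished, then $e_+$ and $e_-$ would lie in the Lagrangian $\overline{\TT}$, contradicting $\langle e_+,e_-\rangle\ne0$.
\end{proof}

Combining Proposition~\ref{prop:transvection} with Theorem~\ref{thm:rankone}, we obtain the main result.

\begin{theo}\label{thm:main}
Let $p$ be an odd prime unramified in the number field $F$. Let $A$ be a simple abelian variety over $F$ with good reduction above $p$. If \textup{(H1)} and \textup{(H2)} hold for some prime $v\mid p$ of degree one, then $A(F(\mu_{mp^\infty}))$ is finitely generated for every $m\ge1$.\qed
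\end{theo}

\begin{rema}\label{rem:parity}
Without (H1), it can happen that $W=U\oplus U^*(1)$ with $U$ Lagrangian. Then $\overline{\TT}$ is the sum of two subspaces that are isotropic for every form in $\QQ(B)$, and all these forms have even rank. Theorem~\ref{thm:quadrics} still holds. To use it, one would need a transcendence theorem for quadratic relations between abelian logarithms, which we do not have.
\end{rema}

\subsection{Special cases}

\subsubsection{Almost ordinary reduction}
An abelian variety of dimension $g$ in characteristic $p$ is \emph{almost ordinary} if its $p$-rank is $g-1$. It then has exactly two non-ordinary Frobenius eigenvalues, both of slope $1/2$.

\begin{coro}\label{cor:almost}
Let $A$ be simple over $F$. Suppose that its reduction at a prime $v\mid p$ of degree one is almost ordinary with no supersingular isogeny factor, and that it is ordinary at the other primes above $p$. Then $A(F(\mu_{mp^\infty}))$ is finitely generated for every $m$. In particular, this holds for every $A/\Q$ of dimension at least $2$ whose reduction at $p$ is simple and almost ordinary.
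\end{coro}
\begin{proof}
Here $k=1$ and there are no remaining non-ordinary roots. If $\alpha_1^a=p^b$ with $a\ne0$, then $a=2b$, so $\alpha_1^2/p$ is a root of unity. The simple factor of the reduction with eigenvalue $\alpha_1$ would then be supersingular. So (H2) holds.
\end{proof}

\subsubsection{Frobenius polynomials with maximal Galois group}

\begin{coro}\label{cor:weyl}
Let $A/\Q$ have dimension $g\ge2$ and good reduction at $p$. Suppose that $P_p$ has Galois group $\{\pm1\}^g\rtimes S_g$, and that the multiplicity of the slope $1/2$ is congruent to $2$ modulo $4$. Then $A(\Q(\mu_{mp^\infty}))$ is finitely generated for every $m$.
\end{coro}
\begin{proof}
The polynomial $P_p$ is irreducible, so $A$ is simple. Consider a relation violating (H2), in which $\alpha_i$ has exponent $a\ne0$. Apply the automorphism that exchanges $\alpha_i$ with $p/\alpha_i$ and fixes the other roots. It gives $(\alpha_i^2/p)^a=1$. The splitting field of $P_p$ is then abelian, which is impossible for $g\ge2$.
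\end{proof}

\subsection{Points on curves}

\begin{coro}\label{cor:curves}
Let $C/F$ be a smooth projective geometrically connected curve. Suppose that its Jacobian has a quotient $A$ satisfying the hypotheses of Theorem~\ref{thm:main}. Then $C(F(\mu_{mp^\infty}))$ is finite for every $m$.
\end{coro}
\begin{proof}
Conditions (H1) and (H2) force $\dim A\ge2$. A divisor of positive degree on $C$ gives a non-constant map $C\to A$ over $F$. Since $A$ is simple, the image is not a translate of an elliptic curve, so it has geometric genus at least $2$. By Theorem~\ref{thm:main}, all its points over $F(\mu_{mp^\infty})$ are defined over a single number field. They are finite in number by Faltings' theorem \cite{Faltings}.
\end{proof}

We end with an explicit family. The curve $y^2=x^5+x^4-1$ has genus $2$ in characteristic $3$. It has $3$ points over $\F_3$ and $15$ points over $\F_9$, so its Frobenius polynomial is
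\[
X^4-X^3+3X^2-3X+9.
\]
The slopes are $0,\frac12,\frac12,1$. If $\alpha$ is a root, then $\alpha$ is not real and $\alpha+3/\alpha=(1\pm\sqrt{13})/2$, so the polynomial is irreducible. The curve $y^2=x^5+x$ is ordinary in characteristic $3$, since its Cartier--Manin matrix is $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

Now let $F$ be any number field in which $3$ is unramified and has a prime divisor $v$ of degree one. Let $f\in\OO_F[x]$ be any quintic that is congruent to $x^5+x^4-1$ modulo $v$, and to $x^5+x$ modulo the other primes above $3$. Let $J$ be the Jacobian of $y^2=f(x)$. By Corollaries~\ref{cor:almost} and~\ref{cor:curves}, the group $J(F(\mu_{m3^\infty}))$ is finitely generated and the curve has finitely many points over $F(\mu_{m3^\infty})$, for every $m$. When $f$ has Galois group $S_5$, which is the generic case, we have $\End(J_{\Qb})=\Z$ by \cite{Zarhin}. Such a Jacobian is not of $\GL_2$-type, so Kato's theorem does not apply to it, even for $F=\Q$.

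\end{document}
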